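# Proper Interval Decompositions of Subspace Lattices Exist Only in Bounded Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Tutte partitions of Byrne and Fulcher are built from proper interval decompositions of the subspace lattice of $\mathbb F_q^n$, and it is an open problem which of these lattices have one. We prove that there is an absolute constant $n_0$ such that none with $n\ge n_0$ does, whatever the field. More strongly, a family of disjoint atom–coatom intervals has $o(q^{n-1})$ members as $n\to\infty$, uniformly in $q$. In the other direction, we construct a proper interval decomposition of $\mathbb F_p^5$ for every prime $p\equiv1\pmod 3$.

## 1. Introduction

Deletion and contraction split a Boolean lattice into two intervals, and repeated splitting yields the Tutte polynomial of a matroid. The Goldman–Rota recurrence $G_n=2G_{n-1}+(q^{n-1}-1)G_{n-2}$ for the number of subspaces of $\mathbb F_q^n$ suggests a $q$-analogue: a partition of the subspace lattice into two intervals of length $n-1$ and $q^{n-1}-1$ intervals of length $n-2$. Such a partition is called a *proper interval decomposition*. Byrne and Fulcher [5] use it both to construct Tutte partitions of $q$-matroids and to state their deletion–contraction axiom. They record as open the question of when it exists.

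The question goes back to Faigle and Kruse. Hitzemann and Hochstättler [12] showed that $\mathbb F_2^n$ has such a decomposition exactly when $n\le4$, that $\mathbb F_3^5$ has one, and that every finite-dimensional real space has one. We know of no earlier non-existence result for $q>2$.

We settle the question in all large dimensions, over all finite fields at once. Theorem 6 states that for every $\delta>0$ and all $n\ge n_0(\delta)$, a family of disjoint atom–coatom intervals has fewer than $\delta q^{n-1}$ members. It follows that a $q$-matroid of rank one and large dimension has a Tutte partition only if it is prime-free. Dimension five behaves differently: Theorem 28 gives decompositions over infinitely many fields.

For a fixed characteristic, a short rank argument suffices. The difficulty is uniformity in the field, since for each $n$ there are families of size $c_nq^{n-1}$ over infinitely many fields. Uniformity also has a geometric consequence, as it excludes ovoids in hyperbolic quadrics of large rank. The bound of Blokhuis and Moorhouse [1] does this only for ranks that grow with the characteristic.

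Our proof rests on a sum–product theorem for vector spaces, Theorem 9. Related results are those of Bourgain [3] and Tao [17] for subsets of a field or ring, and of Bloom [2] for function fields. We use the entropy methods of [10, 11], an entropic form of Petridis's minimisation argument [14], Flanders's compression of spaces of matrices [9], a process modelled on Arıkan's polarisation, and Ruzsa's covering argument [15].

Section 2 collects notation and standard tools. Section 3 states the main theorem and treats bounded characteristic. Section 4 proves the sum–product theorem. In Section 5 we show that a large family concentrates on a subspace over a subfield, and in Section 6 we show that this is impossible. Section 7 returns to Tutte partitions and gives the construction in dimension five.

## 2. Preliminaries

**Notation 1.** Let $q=p^h$ with $p$ prime, $V=\mathbb F_q^n$ and $N=q^n$. The constants $c,C>0$ may change from line to line. They and all implied constants are absolute unless a subscript says otherwise.

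Let $R=\mathbb F_q\times\mathbb F_q$, with idempotents $e_1,e_2$ and involution $\overline{(a,b)}=(b,a)$. We identify $\mathbb F_q$ with the diagonal. A subring $F$ of $R$ is either a field or equal to $e_1F\times e_2F$. The ring $R$ acts coordinatewise on $W=V\times V^*$. For $w=(x,\xi)$ and $w'=(x',\xi')$, put
$$\langle w,w'\rangle=(\xi'(x),\xi(x')),\quad Q(w)=\xi(x),\quad B(w,w')=\xi'(x)+\xi(x'),\quad \chi(w,w')=\psi(B(w,w')),$$
where $\psi$ is a non-trivial additive character of $\mathbb F_q$. Then $\chi(\lambda w,w')=\chi(w,\bar\lambda w')$ and
$$\sum_{\lambda\in R}\chi(\lambda w,w')=q^2\,\mathbf 1[\langle w,w'\rangle=0].\tag{1}$$
We write $2P,3P,\dots$ for sumsets and $\lambda P$ for dilates. The symbol $\mu_S$ denotes the uniform distribution on $S$, or a random variable with that law.

**Definition 2.** A *flag interval* of the subspace lattice $\mathcal L(V)$ is an interval from an atom to a coatom. A *proper interval decomposition* is a partition of $\mathcal L(V)$ into $[a,V]$, $[0,b]$ and $q^{n-1}-1$ flag intervals, where the atom $a$ and the coatom $b$ are complements. A *Tutte partition* of a $q$-matroid is a partition of $\mathcal L(V)$ into prime-free intervals whose bottoms are independent and whose tops are spanning [5].

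**Definition 3.** Let $L\ge2$. A set $P=-P\ni0$ is an *$L$-approximate group* if $2P$ is covered by $L$ translates of $P$. We write $S\sim_LS'$ if $|S-S'|\le L\min(|S|,|S'|)$. The set of *$L$-multipliers* of $P$ is
$$\Gamma_L(P)=\{\lambda\in R^*:P\sim_L\lambda P\}.$$
A subset of $R^*$ is *separated* if the differences of its distinct elements are units.

The next two lemmas are standard. For the first, see [19, Chapter 2], [4] and [18, Lemma 1.4.1].

**Lemma 4.** *Let $P,P'$ be $L$-approximate groups.*

1. *If $S\sim_LS'\sim_LS''$, then $S\sim_{L^2}S''$.*
2. *Up to replacing $L$ by $L^{O(1)}$, the following are equivalent: $P\sim_LP'$; each set is covered by $L$ translates of the other; $|2P\cap2P'|\ge\max(|P|,|P'|)/L$; $d(\mu_P,\mu_{P'})\le\log L$, with $d$ as below.*
3. *If $\lambda,\lambda'\in\Gamma_L(P)$, then $|P+(\lambda-\lambda')P|\le L^{O(1)}|P|$. Each integer $0<k<p$ is an $L^{O(\log 2k)}$-multiplier of $P$.*
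4. *(Balog–Szemerédi–Gowers.) If $\mu$ is a symmetric probability measure with $\|\mu*\mu\|_2\ge\|\mu\|_2/L$, then a translate of some $L^{O(1)}$-approximate group of size at most $L^{O(1)}\|\mu\|_2^{-2}$ has mass at least $L^{-O(1)}$.*

We write $H$ for entropy and $I$ for mutual information. The Ruzsa distance is $d(X,Y)=H(X-Y)-\frac12H(X)-\frac12H(Y)$, computed for independent $X,Y$. For the following facts see [16] and [11]; parts 3 and 4 come from the fibring inequality and Proposition 1.2 of [11].

**Lemma 5.**

1. *The distance $d$ is symmetric and obeys the triangle inequality. Moreover $|H(X)-H(Y)|\le2d(X,Y)$ and $d(X,-Y)\le3d(X,Y)$.*
2. *For independent $X,Y,Z$, we have $H(X+Y+Z)-H(X+Y)\le H(X+Z)-H(X)$.*
3. *For a homomorphism $\pi$, we have $d(X,Y)\ge d(\pi X,\pi Y)+\mathbb E\,d\big((X|\pi X),(Y|\pi Y)\big)$, with independent conditionings.*
4. *If $k=1+d(X,X)$, then $d(X,\mu_P)=O(k)$ for some $e^{O(k)}$-approximate group $P$.*

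## 3. Disjoint flag intervals

In this section we state our main result and prove it in bounded characteristic.

**Theorem 6.** *For every $\delta>0$ there is $n_0(\delta)$ such that, for every prime power $q$ and every $n\ge n_0(\delta)$, any family of pairwise disjoint flag intervals in $\mathcal L(\mathbb F_q^n)$ has fewer than $\delta q^{n-1}$ members.*

A flag interval $[\langle x\rangle,\ker\xi]$ is represented by $w=(x,\xi)$, with $x,\xi\ne0$ and $Q(w)=0$. The intervals represented by $w$ and $w'$ meet if and only if $\langle w,w'\rangle=0$.

**Example 7.** The exponent $n-1$ cannot be lowered. Let $p\equiv1\pmod4$, and let $z\in\mathbb Z[i]^{n-1}\setminus\{0\}$ have all real and imaginary parts in $[0,\sqrt{p/2n}]$. Reduce $w_z=\big((z,1),(\bar z,-|z|^2)\big)$ modulo a Gaussian prime above $p$. Then $Q(w_z)=0$, and $B(w_z,w_{z'})=-|z-z'|^2\ne0$ for $z\neq z'$. This gives at least $(p/2n)^{n-1}-1$ disjoint flag intervals. Related lifting constructions appear in [6, 13].

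The next proof combines the fooling-set bound of [7] with a $p$-rank estimate in the style of [1].

**Proposition 8.** *A family of pairwise disjoint flag intervals has at most $4n^{2(p-1)h}$ members. In particular, Theorem 6 holds when $p$ is bounded.*

*Proof.* Let $(x_i,\xi_i)$ represent the intervals, and put $M_{ij}=1-\xi_i(x_j)^{q-1}$. The entrywise product of $M$ and $M^T$ is the identity, so the family has at most $\operatorname{rk}(M)^2$ members. Since $\xi(x)^{q-1}=\prod_{k<h}(\xi(x)^{p-1})^{p^k}$, we have $\operatorname{rk}M\le1+n^{(p-1)h}$. ∎

## 4. Approximate groups with many multipliers

The main result of this section is Theorem 9. An essential feature is that the number of multipliers may be a small power of the approximation constant.

**Theorem 9.** *There is $C$ such that the following holds for $D\ge C$ and $A=D^C$. Let $P\subseteq W$ be an $L$-approximate group and let $\Gamma\subseteq\Gamma_L(P)$ be separated. Suppose that*
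$$L\le|\Gamma|^D,\qquad \log|\Gamma|\ge A,\qquad |P|>\big(q^{A}\max_i|4P\cap e_iW|\big)^3 .$$
*Then the subring $F$ generated by $\Gamma$ is a field, and $P\sim_{|F|^A}U$ for some $F$-subspace $U$ of $W$.*

Throughout the section we put $g=\log|\Gamma|$, $f=\log|F|$ and $\kappa=Dg$. We begin with the case of very many multipliers, which is close to the results of [17].

**Lemma 10.** *Let $P'$ be a $K$-approximate group in an $F$-module, and let $\Gamma'\subseteq\Gamma\cap\Gamma_K(P')$ satisfy $|\Gamma'|\ge K^C$. Then $P'\sim_{K^{O(1)}}U$ for a subgroup $U$ with $\gamma U=U$ for all $\gamma\in\Gamma'$.*

*Proof.* Choose $k=K^{O(1)}$ so that all the sets $\gamma P'$ and $(\gamma-\gamma')^{-1}(2P')$, for distinct $\gamma,\gamma'\in\Gamma'$, are covered by $k$ translates of $P'$. Let $\nu(u)$ be the least number of translates of $P'$ that cover $\Gamma'u$.

Suppose that one translate contains $\gamma_0u,\dots,\gamma_ku$, for distinct $\gamma_i\in\Gamma'$. For each $\gamma\in\Gamma'$, two of the vectors $\gamma\gamma_iu$ then lie in a common translate, so $\gamma u\in(\gamma_i-\gamma_j)^{-1}(2P')$ for some $i\ne j$. Hence $\nu(u)\le k^3$.

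In particular, $\nu(u)<|\Gamma'|/k$ implies $\nu(u)\le k^3$. As $\nu(u-v)\le K\nu(u)\nu(v)$ and $\nu(\gamma u)\le k\nu(u)$, the set $U=\{u:\nu(u)\le k^3\}$ is a $\Gamma'$-invariant subgroup.

Each $u\in U$ satisfies $(\gamma-\gamma')u\in2P'$ for a proportion $K^{-O(1)}$ of the pairs $\gamma\ne\gamma'$. Averaging gives $|U\cap2P'|\ge K^{-O(1)}|U|$. Conversely, for each pair, at least $K^{-O(1)}|P'|$ vectors $u\in2P'$ satisfy $(\gamma-\gamma')u\in2P'$. So $K^{-O(1)}|P'|$ vectors of $2P'$ do so for a proportion $K^{-O(1)}$ of the pairs. These vectors lie in $U$ by the second paragraph. Now apply Lemma 4(2). ∎

**Lemma 11.** *There is a distribution $\omega$ on $\Gamma\cup\{1\}$, with $\omega(1)\ge\frac14$ and $\omega\ge\frac14\mu_\Gamma$, that has the following property. If $Z$ takes values in an $F$-module and $k=1+\mathbb E_{\gamma\sim\omega}d(Z,\gamma Z)\le cg$, then $d(Z,\mu_U)=O(k)$ for some $F$-submodule $U$.*

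*Proof.* Both projections $e_i$ are injective on $\Gamma$. Fewer than $|\Gamma|$ elements of $\mathbb F_q$ lie in subfields of size less than $|\Gamma|/2$. So we can choose $\theta_{i,0},\theta_{i,1},\ldots\in\Gamma$ such that the fields $K_{i,t}=\mathbb F_p(e_i\theta_{i,0},\dots,e_i\theta_{i,t})$ increase strictly to $e_iF$ and satisfy $\log|K_{i,t}|\ge2^{t-1}g$. These elements, with one further $\theta\in\Gamma$, generate $F$. Choose $\omega$ with $\omega(\theta)\gg1$ and $\omega(\theta_{i,t})\gg2^{-t}$.

We have $d(Z,\gamma Z)\le8k$ for $\gamma=1$ and for half of $\Gamma$. Lemmas 5(4) and 10 give a subgroup $U$, invariant under that half, with $d(Z,\mu_U)=O(k)$. Therefore
$$\mathbb E_\omega\log[U:U\cap\gamma U]=O(k).\tag{2}$$
Let $F'\subseteq F$ be the subring preserving $U$, so that $|e_iF'|\ge|\Gamma|/2$. If $\gamma\in\Gamma\setminus F'$, then $U/(U\cap\gamma U)$ is a non-zero $F'$-module. Thus (2) forces $\theta,\theta_{1,0},\theta_{2,0}\in F'$.

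Suppose that $F'\ne F$, and take $\gamma=\theta_{i,t}\notin F'$ with $t$ minimal. If $F'$ is a field, then $|F'|\ge|K_{i,t-1}|$. If $F'$ is a product, then $\gamma$ moves some $e_lU$, so $e_lF'\ne e_lF$ and hence $e_lF'\supseteq K_{l,t-1}$. In both cases $\log[U:U\cap\gamma U]\ge2^{t-2}g$, which contradicts (2). ∎

From now on $\gamma$ has law $\omega$. A *combination* of $X$ is a sum of independent copies of $X$ with coefficients in $F^*$.

**Lemma 12.** *Let $0<\eta\le1/16$. There is a $P$-valued $X$ with $H(X)\ge\log|P|-\kappa/\eta$ such that every combination $Y$ of $X$ satisfies*
$$\mathbb E\,d(Y,\gamma Y)\ll\kappa+\eta\big(H(Y)-H(X)\big).\tag{3}$$

*Proof.* Choose $P$-valued $X,X^\circ$ minimising
$$\Phi(X,X^\circ)=\mathbb E\,d(X,\gamma X^\circ)-\eta H(X)-\eta H(X^\circ).$$
Comparison with $(\mu_P,\mu_P)$ gives the bound on $H(X)$, and also $\mathbb E\,d(X,\gamma X^\circ)\le\kappa$.

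Let $Y^\circ$ be the combination of $X^\circ$ with the same coefficients as $Y$. For $a\in F^*$, Lemma 5(3) and the chain rule give
$$\Phi(Y,Y^\circ)+\Phi(X,X^\circ)\ge\Phi(Y+aX,Y^\circ+aX^\circ)+\mathbb E\,\Phi\big((X|Y+aX),(X^\circ|Y^\circ+aX^\circ)\big).$$
The last term is at least $\Phi(X,X^\circ)$. By induction, $\Phi(Y,Y^\circ)\le\Phi(X,X^\circ)$.

Put $\Delta=\mathbb E\,d(Y,\gamma Y^\circ)$. Then $d(Y,Y^\circ)\le4\Delta$ and $d(X,X^\circ)\le4\kappa$, so
$$\Delta\le\kappa+2\eta\big(H(Y)-H(X)\big)+8\eta(\Delta+\kappa).$$
Finally, $\mathbb E\,d(Y,\gamma Y)\le5\Delta$. ∎

Let $C_1$ be a large constant. Put $s=\lceil D^{C_1}f/g\rceil$ and $\eta=\kappa/(D^{C_1+3}f)$, and fix $X$ as in Lemma 12. The right side of (3) is then $O(\kappa)$ whenever $H(Y)\le H(X)+D^{C_1+3}f$.

Call $u$ *rich for $Y$* if some random $\lambda\in\Gamma$, independent of $Y$, satisfies
$$H(\lambda)\ge g/2,\qquad H(Y+\lambda u)\le H(Y)+g/8.$$
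By Lemma 5(2), richness survives the addition of an independent summand to $Y$.

**Lemma 13.** *There is a combination $Y^*$, having $X$ as a summand, with $H(Y^*)\le H(X)+D^{C_1+2}f$, for which at least $|P|\,|F|^{-D^{O(1)}}$ vectors of $2P$ are rich.*

*Proof.* At least half of the elements $\lambda\in\Gamma$ satisfy $d(X,\lambda X)=O(\kappa)$. A *state* $(\lambda,\Omega,Y)$ consists of a random element $\lambda$ of this half, a variable $\Omega$ coupled with $X$, and a sum $Y$ of independent terms $a(X_1-X_2)$ with $a\in F^*$. Here $\lambda$, $(X,\Omega)$ and $Y$ are independent. The *rank* of the state is
$$m=I(X;Y+\lambda X\mid\Omega,\lambda).$$
As $Y$ is symmetric, the sign of $\lambda$ does not affect $m$. We start with $\lambda$ uniform, $\Omega$ trivial and $Y=X_1-X_2$, so that $m=O(\kappa)$.

*Step 1: reducing the rank.* Let $(X',\Omega',Y')$ be an independent copy of $(X,\Omega,Y)$. Put
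$$m_0=I\big(X+X';\,Y+Y'+\lambda(X+X')\mid\Omega,\Omega',\lambda\big),$$
and let $m_1$ be the rank of the state $(\lambda,(\Omega,\Omega',X+X'),Y)$. The chain rule, applied to the information that $(Y+\lambda X,Y'+\lambda X')$ carries about $(X,X')$, gives $m_0+m_1\le2m$.

Take $s$ independent copies of $\lambda$, resample them conditionally on their sum, and negate the new sample. This gives $\zeta=(\zeta_1,\dots,\zeta_{2s})$ with $\sum\zeta_i=0$ and $H(\zeta)\ge2sH(\lambda)-f$. Each $\zeta_i$ has the law of $\lambda$ up to a fixed sign.

Let $(X_i,\Omega_i)$, $0\le i\le2s$, be independent copies of $(X,\Omega)$, and let the $Y_i$ be independent copies of $Y+Y'$. Put $O_i=Y_i+\zeta_i(X_i+X_0)$ for $i\ge1$, and condition throughout on $\zeta$ and all the $\Omega_i$. The noises $Y_i$ are independent, so $I(X_0,\dots,X_{2s};O)\le2sm_0$. On the other hand, $X_0$ cancels in $\sum O_i$, so this information is at least
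$$I\Big(X_1,\dots,X_{2s};\ \sum_iY_i+\sum_i\zeta_iX_i\Big)+I\big(X_0;\,(Y_i+\zeta_iX_0)_i\big).\tag{4}$$

For each $i$ and each value of $\zeta_{<i}$, let $\lambda'$ have the conditional law of $\zeta_i$, with its sign corrected. Consider the two states
$$\Big(\lambda',\ \Omega,\ \sum_lY_l+\sum_{l<i}\zeta_l(X_l-X_l')\Big),\qquad\Big(\lambda',\ \big(\Omega,(Y_l+\zeta_lX)_{l<i}\big),\ Y+Y'\Big).$$
Let $m_2,m_3$ be their mean ranks, with $i$ uniform. Expand the first term of (4) by the chain rule in decreasing order of $i$. Adding noise, and forgetting $\Omega_l$ for $l\ne i$, can only decrease each summand, so this term is at least $2sm_2$. The second term equals $2sm_3$. Hence $m_1+m_2+m_3\le2m$.

One of $m_1,m_2,m_3$ is therefore at most $2m/3$. Also $\mathbb E\,H(\lambda')\ge H(\lambda)-f/2s$. By Markov's inequality there is a new state of rank at most $4m/5$ with
$$g-H(\lambda')\le10\big(g-H(\lambda)+f/2s\big).$$
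In passing to it, $H(Y)$ grows by $O(s\kappa)$, by (3) and Lemma 5(2). The quantity $\log|2P|-H(X|\Omega)$ at most doubles, or grows by $O(s\kappa)$.

After $O(\log D)$ rounds, provided that $C_1$ is large enough, we reach a state with
$$m\le g/1000,\qquad H(\lambda)\ge0.99g,\qquad H(X|\Omega)\ge\log|2P|-D^{O(1)}f.$$
The total growth of $H(Y)$ is $O(s\kappa\log D)$, so the right side of (3) was $O(\kappa)$ throughout.

*Step 2: finding rich vectors.* The entropy of a sum of $k$ copies of $Y$ is concave in $k$. By (3) it exceeds $H(Y)$ by $O(\kappa\log k)$ for $k\le2D^2$. So the sum $Y^*$ of $\lceil D^2\rceil$ copies satisfies $H(Y^*+Y)\le H(Y^*)+g/1000$.

Let $X''$ be a conditionally independent copy of $X$ given $(Y+\lambda X,\Omega,\lambda)$, and put $u=X-X''\in2P$. Then $Y+\lambda u$ has the law of $Y$, and $I(X'';\lambda,X,Y\mid\Omega)=m$. Therefore
$$H(\lambda\mid u,Y)\ge H(\lambda)-m,\qquad H(Y^*+\lambda u\mid u,Y)\le H(Y^*+Y).$$
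By Markov's inequality, $u$ is rich for $Y^*$ with probability at least $0.9$. Since $u\in2P$ and $H(u)\ge H(X|\Omega)-m$, the count follows. ∎

For a submodule $T$, define
$$\operatorname{def}_Y(T)=H(Y+\mu_T)-H(Y)=\log|T|-H(Y\mid Y\bmod T).$$
This is monotone and subadditive in $T$. It does not increase when an independent summand is added to $Y$.

**Lemma 14.** *Let $u$ be rich for $Y$, and suppose that $e=\operatorname{def}_Y(Fu)\ge C$. If $Y'$ is an independent copy of $Y$, then*
$$\mathbb E\operatorname{def}_{Y-\gamma Y'}(Fu)\le e-c\min(e,g).$$

*Proof.* Let $Z,Z'$ be the fibres of $Y,Y'$ modulo $Fu$, translated into $Fu$. Conditioning on both cosets shows that the expected decrease is at least $\Delta=\mathbb E\,d(Z,\gamma Z')$. We may assume that $\Delta\le cg$.

Fix a fibre $Z_0$ with $\mathbb E\,d(Z,\gamma Z_0)\le\Delta$. Then $\mathbb E\,d(Z,Z_0)\le4\Delta$ and $\mathbb E\,d(Z_0,\gamma Z_0)\le5\Delta$. Lemma 11 gives a submodule $U\subseteq Fu$ with $\mathbb E\,d(Z,\mu_U)=O(\Delta+1)$. If $\lambda$ witnesses richness, then Lemma 5(2) gives
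$$g/8\ge\mathbb E\big[H(Z+\lambda u)-H(Z)\big]\ge H(\lambda u\bmod U)-2\,\mathbb E\,d(Z,\mu_U).$$
If $u\notin U$, then $H(\lambda u\bmod U)=H(\lambda)\ge g/2$ because $\Gamma$ is separated, a contradiction. So $U=Fu$, and $e=O(\Delta+1)$. ∎

*Proof of Theorem 9.* Let $\tau=f/D^{C_2}$, where $C_2$ is chosen below. Starting from $Y^*$, replace $Y$ by $Y-\gamma Y'$ a total of $k=\lceil Df/g\rceil$ times, with independent choices of $\gamma$. By (3), and since $\eta k\le1$, the expected final value of $H(Y)-H(X)$ is $D^{O(1)}f$.

For a rich $u$, put $e=\operatorname{def}_Y(Fu)$ and consider $e/g+\log(1+e/\tau)$. This quantity never increases. By Lemma 14 it drops by $\gg1$ in expectation while $e>\tau$. Initially it is at most $f/g+O(C_2\log D)$. So finally $e\le\tau$ with probability at least $3/4$.

Fix a good outcome by Markov's inequality, and add an independent copy of $\mu_P$ to $Y$. This costs at most $\log|2P|-H(X)$ in entropy. We obtain $A_0=D^{O(1)}$, independent of $C_2$, and a set $\mathcal R\subseteq2P$, such that
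$$\max_y\Pr[Y=y]\le\frac1{|P|},\qquad H(Y)\le\log|P|+A_0f,\qquad|\mathcal R|\ge|P|e^{-A_0f},$$
and $\operatorname{def}_Y(Fu)\le\tau$ for all $u\in\mathcal R$. Choose $C_2$ so that $\tau\le f/(200A_0)$.

Suppose that $F$ is not a field, and say $|e_1F|\ge|F|^{1/2}$. Let $T$ be the $F$-span of $e_1\mathcal R$, and let $M=\max_i|4P\cap e_iW|$. Subadditivity over a basis gives $\operatorname{def}_Y(T)\le\frac12\log|T|$. Hence
$$A_0f+\log M\ge H(Y)-H(e_2Y)\ge\tfrac12\log|T|\ge\tfrac12\log(|\mathcal R|/M).$$
This says that $|P|\le(q^{2A_0}M)^3$, contrary to hypothesis. So $F$ is a field.

Put $E_t=\{u:\operatorname{def}_Y(Fu)\le t\}$. These sets are $F$-invariant and satisfy $E_t+E_{t'}\subseteq E_{t+t'}$. Let $G$ be the set of values of $Y$ that have probability at least $e^{-10A_0f}/|P|$. By Markov's inequality, $\Pr[Y\notin G]\le1/10$.

If $E_{f/2}$ contained more than $|G|$ one-dimensional subspaces $\ell$, then $|G\cap(y+\ell)|$ would have mean at most $2$ for each $y$. That would give
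$$f/2\le\mathbb E_\ell\, H(Y\mid Y\bmod\ell)\le2\log2+f/10,$$
which is false. Thus $|E_{f/2}|\le|P|e^{(10A_0+1)f}$.

Let $E=E_\tau\supseteq\mathcal R$. Suppose that $T$ is spanned by $t$ independent vectors of $3E$ and that $T\cap2E=0$. Then $T+E$ has $|F|^t|E|$ elements and lies in $E_{(3t+1)\tau}$. This rules out $t=\lceil12A_0\rceil$. For a maximal such $T$ we have $3E\subseteq T+2E$. So $U=T+2E$ is a subspace, with $\mathcal R\subseteq U\subseteq E_{f/2}$. Lemma 4(2) completes the proof. ∎

## 5. From a large family to a subspace

We now suppose that Theorem 6 fails for some $\delta$. The main result of this section, Proposition 23, shows that a counterexample concentrates on a subspace with few multipliers.

**Notation 15.** Choose $\varepsilon$ small in terms of $\delta$, and put $K_0=\lceil\exp(\varepsilon^{-C_3})\rceil$ for a large constant $C_3$. Then $K_0^\varepsilon\ge4/\delta$, so constant factors can be absorbed into $L^{O(\varepsilon)}$ when $L\ge K_0$. By Proposition 8, there is a counterexample with both $n$ and $p$ as large as we wish in terms of $\varepsilon$.

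Let $\mathcal O\subseteq W$ represent its intervals, discarding some if necessary so that $\delta N/q\le|\mathcal O|\le N/q$. Put $\mathcal C=R^*\mathcal O$. Each element of $V$ or $V^*$ is a coordinate of fewer than $q$ points of $\mathcal C$. Two points of $\mathcal C$ satisfy $\langle x,y\rangle=0$ exactly when they lie in the same $R^*$-orbit. So (1) gives
$$\sum_{\lambda\in R}\mathbb E_{x,y\in S}\,\chi(\lambda x,y)\le q^4/|S|\qquad(\emptyset\ne S\subseteq\mathcal C).\tag{5}$$

For a probability measure $\mu$ on $W$, put $\hat\mu(y)=\sum_x\mu(x)\chi(x,y)$ and $\|\mu\|^2=N\sum_x\mu(x)^2$. Let $\tilde\mu$ be the law of the difference of two independent samples. Let $\sigma(\mu,\nu)$ be the operator norm of the kernel $\chi$ between $L^2(\mu)$ and $L^2(\nu)$. Then
$$\sigma(\mu,\nu)\ge\mathbb E_\nu|\hat\mu|,\qquad\sigma(\mu,\nu)^4\le\sum_{x,y}\tilde\mu(x)\tilde\nu(y)\chi(x,y)=\mathbb E_{\tilde\nu}|\hat\mu|^2,\tag{6}$$
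since the double sum is the sum of the fourth powers of the singular values.

**Lemma 16.** *If $S\subseteq\mathcal C$ and $|S|\ge q^{n/2}$, then $\sum_{y\in\mathcal C}|\hat\mu_S(y)|\ge|\mathcal O|/2$.*

*Proof.* By (1), $\sum_{y\in\mathcal O}\sum_{\lambda\in R}\hat\mu_S(\lambda y)=q^2$. The term $\lambda=0$ contributes $|\mathcal O|$, and the units contribute $\sum_{y\in\mathcal C}\hat\mu_S(y)$.

The terms $\lambda=(a,0)\ne0$ are Fourier coefficients, at fewer than $q|\mathcal O|$ distinct points, of the second marginal of $\mu_S$. This marginal is bounded by $q/|S|$. By Parseval and Cauchy–Schwarz, these terms contribute at most $(q^2N|\mathcal O|/|S|)^{1/2}\le|\mathcal O|/8$. The terms $(0,b)$ are treated in the same way. ∎

**Definition 17.**

1. A probability measure $\mu$ is *$L$-thick* if $\|\tilde\mu\|\le L$.
2. An *$L$-cell* is an $L$-approximate group $P\subseteq W$ with $N/L\le|P|\le LN$.
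3. An $L$-cell $P$ is an *$L$-piece* of a set $S$ if some $S\cap(w+P)$ supports an $L$-thick measure.
4. Let $\vartheta(S,S')$ be the norm of the $S\times S'$ submatrix of the unitary matrix $\chi/N$. Two cells are *$L$-dual* if $\vartheta(P,P')\ge1/L$.

The function $\vartheta$ is translation-invariant, monotone and subadditive in each argument. Also $\vartheta(\lambda S,S')=\vartheta(S,\bar\lambda S')$ for units $\lambda$. If translates of two $L$-cells support a common $L$-thick measure, then $|2P\cap2P'|\ge N/L^2$, so $P\sim_{L^{O(1)}}P'$.

**Lemma 18.** *Let $P,P_1,P_2$ be $L$-cells, with $P$ and $P_1$ being $L$-dual. Up to replacing $L$ by $L^{O(1)}$, the cells $P$ and $P_2$ are $L$-dual if and only if $P_1\sim_LP_2$.*

*Proof.* One direction follows by covering. For the other, put $\phi_i=|\hat\mu_{P_i}|^2$. By (6), $\sum_{y\in2P}\phi_i(y)\ge NL^{-O(1)}$. Averaging over $z\in4P$, we find $z$ with $\sum_y\phi_1(y)\phi_2(y+z)\ge NL^{-O(1)}$. By Parseval, this sum is at most
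$$N^2\sum_x\tilde\mu_{P_1}(x)\tilde\mu_{P_2}(x)\le N^2\,\frac{|2P_1\cap2P_2|}{|P_1||P_2|}.\qquad∎$$

**Lemma 19.** *Let $\mu,\nu$ be $L$-thick with $\sigma(\mu,\nu)\ge1/L$. Then there are $L^{O(1)}$-dual $L^{O(1)}$-cells $P,P'$ with $\mu(w+P),\ \nu(w'+P')\ge L^{-O(1)}$ for some $w,w'$. In particular, they are $L^{O(1)}$-pieces of the two supports.*

*Proof.* Take a unit vector in $L^2(\nu)$ whose image has norm at least $1/L$. The image is bounded by $1$, so it has modulus at least $1/2L$ on a set $S$ with $\mu(S)\ge1/2L^2$. Every probability measure $\mu'$ on $S$ satisfies $\sigma(\mu',\nu)\ge1/2L$.

Let $\mu_1$ be $\mu$ conditioned on $S$. It is $L^{O(1)}$-thick. By (6), Jensen's inequality and Parseval,
$$L^{-O(1)}\le\mathbb E_{\tilde\nu}|\hat\mu_1|^4\le\|\tilde\nu\|\,\|\tilde\mu_1*\tilde\mu_1\|.$$
Lemma 4(4), applied to $\tilde\mu_1$, gives an $L^{O(1)}$-approximate group $P$ with $|P|\le L^{O(1)}N$ and $\mu_1(w+P)\ge L^{-O(1)}$ for some $w$. Thickness gives $|P|\ge L^{-O(1)}N$.

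Condition $\mu_1$ on $w+P$, and repeat the argument with the roles exchanged. We obtain $L^{O(1)}$-thick measures $\mu_2,\nu_2$ on translates of $P,P'$, with $\sigma(\mu_2,\nu_2)\ge L^{-O(1)}$. By (6), $\sigma(\mu_2,\nu_2)^4\le\vartheta(2P,2P')\|\tilde\mu_2\|\|\tilde\nu_2\|$, and duality follows by covering. ∎

**Lemma 20.** *Suppose that a translate of an $L$-cell $P$ contains at least $N/(qL)$ points of $\mathcal C$, where $L\le q^{O_\varepsilon(1)}$. Then $|e_iP|\ge N/(q^2L)$ and $|4P\cap e_iW|\le(qL)^{O(1)}$, and $\Gamma_L(P)$ is separated.*

*Proof.* The first bound follows from Notation 15, and the second from $|4P\cap e_2W|\,|e_1P|\le|5P|$. If two multipliers differed by a non-zero non-unit $\lambda$, we would have $|e_1P||e_2P|\le|P+\lambda P|\le L^{O(1)}N$. This is false for large $n$. ∎

**Definition 21.** A *$K$-model* is a triple $(S,P,P^*)$ in which $P,P^*$ are $K$-dual $K$-cells, $S\subseteq\mathcal C$ lies in a translate of $P$, $|S|\ge N/(qK)$, and $\mu_S$ is $K$-thick.

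The next lemma is the central step: a model with few multipliers can be replaced by a much better one.

**Lemma 22.** *Let $(S,P,P^*)$ be a $K$-model with $K_0\le K\le q^{O(1)}$. If $|\Gamma_L(P)|\le L^\varepsilon$ for all integers $L\ge K$, then there is a $K^{O(\varepsilon)}$-model.*

*Proof.* By Lemma 18, $|\Gamma_L(P^*)|\le L^{O(\varepsilon)}$ for $L\ge K$. Say that a set *belongs to $P$* if, for all $L\ge K$, each of its $L$-pieces $P'$ satisfies $P'\sim_{L^{O(1)}}P$. The set $S$ belongs to $P$. Put
$$\Delta_L=\{y\in\mathcal C:|\hat\mu_S(y)|\ge1/L\}\qquad(L\ge K).$$

*(i) Every $L$-piece $P'$ of $\Delta_L$ satisfies $P'\sim_{L^{O(1)}}P^*$.* Any measure $\mu$ on $\Delta_L$ has $\sigma(\mu,\mu_S)\ge1/L$. By Lemma 19, $P'$ is therefore dual to a piece of $S$, and hence to $P$. Now apply Lemma 18.

*(ii) If $E\subseteq\Delta_L$ and $|E|\ge N/(qL)$, then $\|\tilde\mu_E\|^2\le L^{O(\varepsilon)}N/(q|E|)$.* Put $M=\max(L,\|\tilde\mu_E\|)$, and put $\sigma_t=\sigma(\mu_E,\mu_{tE})$ for $t\in\mathbb F_q^*$. If $\sigma_t\ge1/J$, then Lemmas 18 and 19, with (i), give $tP^*\sim_{(JM)^{O(1)}}P$. Ratios of such $t$ are multipliers of $P^*$, so there are at most $(JM)^{O(\varepsilon)}$ of them. Summing over dyadic $J$ gives $1+\sum_t\sigma_t\le M^{O(\varepsilon)}$.

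For independent $x,y,z\in E$ we have $Q(x-y+z)=B(x,z)-B(x,y)-B(z,y)$. Since $Q$ vanishes on $E$, it follows that
$$\|\tilde\mu_E\|^2\le\frac N{|E|}\Pr[Q(x-y+z)=0]\le\frac N{q|E|}\Big(1+\sum_t\sigma_t\Big)\le\frac{N\,M^{O(\varepsilon)}}{q|E|}.$$
The right side is at most $LM^{O(\varepsilon)}$. This forces $M=L$, which proves (ii).

*(iii) We have $|\Delta_L|\le L^{O(\varepsilon)}N/q$.* We may assume that $|\Delta_L|\ge N/q$. Suppose that $\lambda\in R^*$ and that $E=\Delta_L\cap\lambda\Delta_L$ has at least $|\Delta_L|/J$ points. By (ii), $\mu_E$ is $LJ$-thick. Lemma 19, applied to $\mu_E$ and $\mu_S$, gives an $(LJ)^{O(1)}$-piece $P'$ of $E$. Both $P'$ and $\lambda^{-1}P'$ are pieces of $\Delta_L$, so (i) gives $\lambda\in\Gamma_{(LJ)^{O(1)}}(P^*)$. Applying Cauchy–Schwarz to the $R^*$-orbits and summing over dyadic $J$, we get
$$|\Delta_L|^2/|\mathcal O|\le\sum_{\lambda\in R^*}|\Delta_L\cap\lambda\Delta_L|\le L^{O(\varepsilon)}|\Delta_L|.$$

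By (iii), the points outside $S'=\Delta_K$ contribute at most $K^{-1+O(\varepsilon)}N/q\le|\mathcal O|/4$ to the sum in Lemma 16. Hence $\sum_{y\in S'}|\hat\mu_S(y)|\ge|\mathcal O|/4$. With (i)–(iii), this shows that $S'$ belongs to $P^*$ and that
$$|S'|\ge K^{-\varepsilon}N/q,\qquad\|\tilde\mu_{S'}\|\le K^{O(\varepsilon)},\qquad\sigma(\mu_{S'},\mu_S)\ge K^{-O(\varepsilon)}.$$

Of $S$ we used only that it belongs to $P$, that $\mu_S$ is $K$-thick, and that $|S|\ge q^{n/2}$. So we may run the argument once more, starting from $S'$ and with $P,P^*$ exchanged, to obtain a set $S''$. Now both $\mu_{S'}$ and $\mu_{S''}$ are $K^{O(\varepsilon)}$-thick, and Lemma 19 applied to them gives the required model. ∎

**Proposition 23.** *There are a field $F\subseteq R$ with $\log|F|\ge\varepsilon^{-2}$, an $F$-subspace $U\subseteq W$, and a number $M=|F|^{A}$ with $A\le\varepsilon^{-O(1)}$, such that:*

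1. *$N/M\le|U|\le NM$;*
2. *some coset $w+U$ contains at least $N/(qM)$ points of $\mathcal C$;*
3. *$|\Gamma_L(U)|\le L^{O(\varepsilon)}$ for all $L\ge M$.*

*Proof.* The measure $\mu_{\mathcal C}$ is $q$-thick, and $\sigma(\mu_{\mathcal C},\mu_{\mathcal C})\ge1/2q^2$ by Lemma 16. So Lemma 19 gives a $q^{O(1)}$-model. Let $K\ge K_0$ be the least integer for which there is a $K$-model $(S,P,P^*)$.

Suppose first that $|\Gamma_L(P)|>L^\varepsilon$ for some integer $L\ge K$. Take the largest such $L$, which is at most $q^{2/\varepsilon}$. Put $\Gamma=\Gamma_L(P)$ and $D=1/\varepsilon$.

Otherwise, Lemma 22 forces $K=K_0$. By Lemma 4(3), the integers $1,\dots,k$ are $k^D$-multipliers of $P$ for $2\le k<p$, where $D=O(\log K_0)$. Take $\Gamma=\{1,\dots,k\}$ with $k=\lceil\exp(D^C)\rceil$.

In both cases Lemma 20 verifies the remaining hypotheses of Theorem 9, which provides $F$ and $U$. Moreover $K\le|F|^D$, and $|\Gamma_{L'}(P)|\le L'^{\,\varepsilon}$ for all integers $L'>|F|^D$. The three properties now pass from $P$ to $U$. ∎

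## 6. The subspace case

In this section we contradict Proposition 23, and so complete the proof of Theorem 6. We shall pass to a smaller coset on which every term in (5) is either equal to $1$ or negligible.

For a subgroup $U'\subseteq U$ and $\lambda\in R$, let $e^{r(\lambda)}$ be the common index of the left and right kernels of the pairing $\chi(\lambda a,b)$ on $U'$. Suppose that $S$ lies in a coset of $U'$, and that each coset of either kernel has $\mu_S$-mass at most $\pi$. Orthogonality of characters then gives
$$\big|\mathbb E_{x,y\in S}\,\chi(\lambda x,y)\big|\le e^{r(\lambda)/2}\pi.\tag{7}$$

**Lemma 24.** *If $L\ge M$ and $[U:U']\le L$, then at most $L^{O(\varepsilon)}$ elements $\lambda\in R$ satisfy $r(\lambda)\le\log L$. Moreover, $\bar F=F$.*

*Proof.* Let $L\le q^{O_\varepsilon(1)}$, and let $\lambda\ne0$ satisfy $r(\lambda)\le\log L$. The kernels of $\lambda$ on $U$ then have index at most $L^3$. By Lemma 20, $e_1U$ and $e_2U$ have index at most $q^2M$ in $V$ and $V^*$. So a non-unit would have kernels of index at least $N/(q^2M)^2$. Thus $\lambda$ is a unit, and $\lambda U\sim_{L^{O(1)}}U^\perp$, where $U^\perp$ is the annihilator of $U$ under $\chi$. Ratios of such elements are multipliers of $U$, which proves the count. For $L\ge q^{2/\varepsilon}$ the count is trivial.

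Next, apply (5) to $S=\mathcal C\cap(w+U)$. Some $\lambda\ne0$ contributes a term of modulus at least $1/2q^2$. By (7), its kernels on $U$ have index $q^{O_\varepsilon(1)}$, so $\lambda U\sim_{L}U^\perp$ for some $L=q^{O_\varepsilon(1)}$. As $U^\perp$ is an $\bar F$-space, $F^*\cup\bar F^*$ consists of $L^2$-multipliers of $U$, and so is separated by Lemma 20. Since $e_1F=e_1\bar F$, we conclude that $F=\bar F$. ∎

In particular, the kernels on any $F$-subspace are again $F$-subspaces. So every non-zero value of $r$ on such a subspace is at least $\log|F|$.

**Lemma 25.** *Let $b_1,b_2$ be bilinear forms, and let $b_0$ be the restriction of $b_1$ to the product of the left and right kernels of $b_1+b_2$. Then $\operatorname{rk}b_1+\operatorname{rk}b_2\ge\operatorname{rk}(b_1+b_2)+2\operatorname{rk}b_0$.*

*Proof.* The left side is the rank of $\begin{pmatrix}b_1+b_2&b_1\\b_1&b_1\end{pmatrix}$. Restrict the second block row and column to the kernels, and eliminate the non-singular part of $b_1+b_2$. What remains has the form $\begin{pmatrix}0&b_0\\b_0&*\end{pmatrix}$. ∎

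*Proof of Theorem 6.* Let $T$ range over the cosets that lie in $w+U$ and meet $\mathcal C$, where the underlying space $U_T\subseteq U$ is an $F$-subspace. With $r$ computed on $U_T$, define
$$\iota=\log[U:U_T],\qquad\alpha=\frac{q\,|\mathcal C\cap T|}{|U_T|},\qquad Z_\beta=\sum_{\lambda\in R}e^{-\beta r(\lambda)}.$$
Let $\Lambda=\{\lambda:r(\lambda)=0\}$, so that $Z_\infty=|\Lambda|$. Let $\Lambda'\subseteq\Lambda$ be the group of those $\lambda$ with $\chi(\lambda x,y)=1$ on $T\times T$. For $\theta$ a large constant multiple of $\varepsilon$, put
$$\Pi(T)=\log|\Lambda'|+\log\alpha-\theta\iota,\qquad G(\beta)=\max_T\big(\log Z_\beta(T)+\Pi(T)\big).$$

*Step 1: bounds on $G$.* By Lemma 24, $Z_\beta\le(Me^\iota)^{\theta/6}$ for $\beta\ge\theta$. Since $|\mathbb E_{x\in T}\psi(tQ(x))|\le e^{-r(t)/2}$ and $Q$ vanishes on $\mathcal C$, we also have $\alpha\le Z_{1/2}$. Hence
$$\log Z_\beta+\Pi\le\tfrac\theta2(\log M-\iota)\qquad(\beta\ge\theta).\tag{8}$$
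The choice $T=w+U$ gives $G(\infty)\ge-2\log M$. So $\phi(\beta)=G(\beta)-G(\infty)$ is convex, decreases to $0$, and satisfies $\phi(\theta)\le3\log M$.

*Step 2: exponential decay of $\phi$.* For $\rho\in R$, intersect the two kernels of $\rho$ in $U_T$. Let $T_\rho\subseteq T$ be a coset of this intersection on which $\mathcal C$ is densest. Then $\Pi(T_\rho)\ge\Pi(T)-2\theta r(\rho)$. Lemma 25, applied to the $\mathbb F_p$-bilinear forms defined by $\lambda$ and $\rho-\lambda$, gives
$$Z_\beta(T)^2\le\sum_\rho e^{-\beta r(\rho)}Z_{2\beta}(T_\rho)\le e^{G(2\beta)-\Pi(T)}Z_{\beta-2\theta}(T).$$
Thus $2G(\beta)\le G(2\beta)+G(\beta-2\theta)$. Writing $\partial(\beta)=\phi(\beta-2\theta)-\phi(\beta)$, this reads $\phi(\beta)-\phi(2\beta)\le\partial(\beta)$. For $\beta\ge4\theta$, convexity gives
$$\partial(2\beta)\le\frac{2\theta}\beta\big(\phi(\beta)-\phi(2\beta)\big)\le\tfrac12\partial(\beta).$$
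Summing over $\beta,2\beta,4\beta,\ldots$ yields $\phi(\beta)\le2\partial(\beta)$, that is, $\phi(\beta)\le\frac23\phi(\beta-2\theta)$. As $A$ is polynomial in $1/\varepsilon$, we obtain
$$\phi(1/6)\le3Ae^{-c/\varepsilon}\log|F|\le\tfrac1{12}\log|F|.\tag{9}$$

*Step 3: the extremal coset.* Let $T$ attain $G(\infty)$, and put $S=\mathcal C\cap T$. By (8), $\iota\le5\theta^{-1}\log M$. Also $\alpha\ge M^{-2}q^{-4}$. Hence $|S|\ge Nq^{-O_\varepsilon(1)}$.

We claim that $\Lambda'=\Lambda$. Fix $x_0\in T$. The vectors $a\in U_T$ with $\chi(\lambda a,x_0)=\chi(\lambda x_0,a)=1$ for all $\lambda\in\Lambda$ form an $F$-subspace of index at most $[\Lambda:\Lambda']^2$. Let $T'$ be its densest coset in $T$. For $\lambda\in\Lambda$, the function $\chi(\lambda x,y)$ is constant on $T'\times T'$. The constant is $1$, as we see by taking $x=y\in\mathcal C$. So passing to $T'$ increases $\Pi$ by at least $(1-2\theta)\log[\Lambda:\Lambda']$, and does not decrease $Z_\infty$. The claim follows from maximality.

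Maximality also shows that any coset of an $F$-subspace of index $e^r$ in $U_T$ has $\mu_S$-mass at most $e^{-(1-\theta)r}$. By (7), the term of $\lambda$ in (5) therefore has modulus at most $e^{-r(\lambda)/3}$. It equals $1$ for $\lambda\in\Lambda$. By (9), $Z_{1/6}\le|F|^{1/12}|\Lambda|$. Consequently,
$$\frac{q^4}{|S|}\ge|\Lambda|-\sum_{\lambda\notin\Lambda}e^{-r(\lambda)/3}\ge|\Lambda|-|F|^{-1/6}Z_{1/6}\ge\frac12.$$
For large $n$ this contradicts the lower bound on $|S|$. ∎

## 7. A return to Tutte partitions

We now draw the consequences for $q$-matroids, and then turn to dimension five.

**Corollary 26.** *There is an absolute constant $n_0$ such that the following hold for all $q$ and all $n\ge n_0$.*

1. *The lattice $\mathcal L(\mathbb F_q^n)$ has no proper interval decomposition.*
2. *A $q$-matroid of rank one on $\mathbb F_q^n$ has a Tutte partition if and only if it is prime-free.*

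*Proof.* Part 1 is Theorem 6 with $\delta=1/2$. For part 2, a prime-free $q$-matroid has the partition with one part. In any other Tutte partition of a rank-one $q$-matroid, the part containing $V$ is $[a,V]$ for an atom $a$. Each of the $q^{n-1}$ coatoms not containing $a$ is the top of its part. The bottoms of these parts are independent, so all but at most one are atoms. This contradicts Theorem 6. ∎

In particular, the deletion–contraction axiom ($q$-P3) of [5] cannot be met in large dimension over any finite field.

**Remark 27.** A partial ovoid of the hyperbolic quadric $Q^+(2n-1,q)$ is a set of points with $Q=0$ on which $B$ is pairwise non-zero. At most two of its points have $x=0$ or $\xi=0$, and the others represent disjoint flag intervals. So it has fewer than $\delta q^{n-1}+2$ points when $n\ge n_0(\delta)$. An ovoid would have $q^{n-1}+1$.

The following construction is inspired by the $E_8$ ovoids of Conway, Kleidman and Wilson [6]. It uses Feit's theorem [8] that every positive definite unimodular Hermitian lattice of rank five over the Eisenstein integers $\mathcal E$ has an orthonormal basis.

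**Theorem 28.** *For every prime $p\equiv1\pmod3$, the lattice $\mathcal L(\mathbb F_p^5)$ has a proper interval decomposition.*

*Proof.* We first find a set $\mathcal K$ of points of $\mathbb F_3^5$ that meets every orthonormal basis exactly once. Let $z=(1,1,1,0,0)$. The form on $z^\perp/\langle z\rangle$ is $-a^2+b^2+c^2$. It has six points of norm one, and orthogonality matches them in three pairs. Choose one point from each pair, and let $\mathcal K$ consist of the points of $z^\perp$ above the chosen ones.

The isotropic vector $z$ has weight three in any orthonormal basis. So exactly two vectors of that basis lie in $z^\perp$. Their images form one of the three pairs, and hence exactly one of them lies in $\mathcal K$.

Write $p=\pi\bar\pi$ in $\mathcal E$. For $v\in\mathcal E^5$, put $x(v)=v\bmod\pi\in V$ and $\xi(v)=\bar v\bmod\pi\in V^*$. This identifies $\mathcal E^5/p\mathcal E^5$ with $V\times V^*$. For a subspace $X\le V$, let
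$$\Lambda_X=\{v:\ x(v)\in X\le\ker\xi(v)\}.$$
This lattice has index $p^5$, and the standard Hermitian form on it is divisible by $p$. After division by $p$ it is therefore unimodular.

By Feit's theorem, the vectors of norm $p$ in $\Lambda_X$ are the unit multiples of five orthogonal vectors. As $p\equiv1\pmod3$, these five reduce modulo $\sqrt{-3}$ to an orthonormal basis of $\mathbb F_3^5$. Exactly one of them reduces into $\mathcal K$.

Hence the intervals $[\langle x(v)\rangle,\ker\xi(v)]$ partition $\mathcal L(V)$, where $v$ runs, up to units, over the vectors of norm $p$ that reduce into $\mathcal K$. Let $v_0$ be the standard basis vector lying in $\mathcal K$. Then $\pi v_0$ and $\bar\pi v_0$ give intervals $[0,b]$ and $[a,V]$, with $a$ and $b$ complementary. All the other intervals are flag intervals, and counting atoms shows that there are $p^4-1$ of them. ∎

By the existence theorem of [5], every $q$-matroid on $\mathbb F_p^5$ therefore has a Tutte partition for these primes.

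## 8. Towards a full classification

Corollary 26 leaves only finitely many dimensions to be decided, and Theorem 28 shows that $n_0\ge6$. Our argument does not give a small value of $n_0$. We do not know whether any finite vector space of dimension six has a proper interval decomposition. Nor do we know the true rate of decay in Theorem 6, although Example 7 shows that the largest possible density is at least about $(2n)^{1-n}$.
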